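\documentclass[11pt]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Err}{\mathcal{E}}
\newcommand{\mm}{\mathcal{M}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}

\title{Non-existence and existence for quasilinear elliptic and parabolic systems beyond the duality pairing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that strongly monotone systems of $p$-Laplace type need not be solvable once the right-hand side leaves the dual of the energy space. For $2\le p<n+1$ and every $q<p$, we construct an autonomous convex integrand with standard ellipticity and a datum in $L^q$ for which neither the elliptic nor the parabolic system has a distributional solution, even locally. If $p<n$, the right-hand side can be an integrable function. The elliptic construction works for $p>3/2$, so the measure data problem for general elliptic systems has a negative answer in the whole range $2-1/n<p<n$. In the opposite direction, every parabolic system with $p<2$ has a very weak solution for all data, and for $p>2$ so does every scalar equation and every odd system. The tools are a weighted a priori estimate for fields near a convex cone and a convex integration scheme.
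\end{abstract}

\section{Introduction}

The subject of this paper is the existence of \emph{very weak solutions} $u:\Omega_T\to\RR^N$ of
\begin{equation}\label{main}
\begin{cases}
u_t-\dv\A(x,t,\nabla u+h)=-\dv |f|^{p-2}f&\text{in }\Omega_T=\Omega\times(0,T),\\
u=0&\text{on }\partial_p\Omega_T,
\end{cases}
\end{equation}
and of its stationary counterpart. Here $\A$ is strongly monotone with the growth of the $p$-Laplacian. For $f,h\in L^p$ the problem is solved by the theory of monotone operators. The equation, however, makes sense as soon as $f$, $h$ and $\nabla u$ belong to $L^q$ with $q\ge\max\{1,p-1\}$. The basic question is whether solutions still exist in this range, where $u$ is no longer an admissible test function.

For $q$ close to $p$, a priori estimates go back to \cite{IS,Lewis} in the elliptic case and to \cite{KL} in the parabolic case. Existence for such $q$ was proved for elliptic systems in \cite{BS}. For \eqref{main} it was proved by Adimurthi, Byun and Kim \cite{ABK}, for scalar equations with small BMO coefficients in Reifenberg flat domains; they single out existence in the full range as a main question. In these results the admissible size of $p-q$ depends on the ellipticity. The full range has been reached for $p=2$ under an asymptotic Uhlenbeck structure \cite{BDS,BBS}. Far below $p$, very weak $p$-harmonic functions may have infinite energy \cite{CT} and Calder\'on--Zygmund estimates may fail \cite{Sch}; see \cite{SS,SV} for recent work. These examples do not decide existence.

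The best known instance of the question is the measure data problem
\begin{equation}\label{measure}
-\dv\A(x,\nabla u)=\mu .
\end{equation}
For scalar equations and $p>2-1/n$ it was solved in \cite{BG}. For systems with $p<n$, existence is known for the $p$-Laplacian and under an additional angle condition on $\A$, see \cite{FR,DHM1,KM}. No such condition is needed for $p=n$ \cite{DHM2}, and for $p>n$ measures lie in the dual space. To the best of our knowledge, it has remained open whether monotonicity and growth suffice when $p<n$.

\emph{We prove that they do not, even for autonomous Euler--Lagrange systems with $p=2$.} For instance, if $n\ge3$ and $n/2<\alpha<n-1$, there is $W\in C^\infty(\RR^{n\times n})$ with $\Lambda_0\le D^2W\le\Lambda_1$ such that
\[
-\dv DW(\nabla u)=\alpha\,\frac{x}{|x|^{\alpha+2}}\in L^1_{\rm loc}
\]
has no $W^{1,1}$ solution in any neighbourhood of the origin. For $\alpha<n/2$ this right-hand side is in $W^{-1,2}_{\rm loc}$, so the restriction on $\alpha$ is sharp. The same happens for the parabolic system, and for other values of $p$ (Theorem \ref{nonexistence}).

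\emph{For parabolic systems, the answer changes exactly at $p=2$.} If $p<2$, then \eqref{main} has a very weak solution for every operator, every bounded open set and all data (Theorem \ref{existence}). If $p>2$, the same holds for scalar equations and for odd systems. In particular, for $p\ne2$ every problem in the class of \cite{ABK} has a very weak solution in the full range of data.

The counterexample describes a material that is soft on a convex cone of matrices and very stiff away from it. We test the equation with the map $x|x|^{-\gamma}$ of De Giorgi's example \cite{DG}, whose gradient lies in that cone. A weighted estimate shows that no gradient can stay close enough to the cone to balance the force. The use of null Lagrangians together with homogeneous maps has a precedent in \cite{SY}. The weighted estimate is related to the compensated integrability results of \cite{Serre,DPR,GRS}. Its proof uses a version of the monotonicity formula for stationary varifolds \cite{Allard}, and the truncation argument of \cite{Lewis} with a truncation adapted to convex cones.

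The existence proof is by convex integration. Its mechanism is that of the staircase laminates of \cite{Faraco,AFS,KMSX}, and the observation that $p\ne2$ produces a gain along a staircase is due to Colombo and Tione \cite{CT}. Oscillating parabolic fields of the kind we use appear in \cite{MRS,Yan}. Since our operators are general systems, we replace explicit laminates by a Liouville theorem and a compactness argument.

The paper is organized as follows. Section \ref{s2} contains the assumptions and the notation, and Section \ref{s3} recalls some known facts. The main theorems are stated in Section \ref{s4}. We prove the weighted a priori estimate in Section \ref{s5}, non-existence in Section \ref{s6}, and existence in Section \ref{s7}.

\section{Preliminaries}\label{s2}

Throughout, $n\ge2$, $1<p<\infty$, $p'=p/(p-1)$ and
\[
q_0:=\max\{1,p-1\}.
\]
The set $\Omega\subset\RR^n$ is bounded and open, $z=(x,t)$, and $B_r$ is the ball of radius $r$ about the origin. Matrices carry the Euclidean scalar product, and the divergence is taken row by row. We write $\mm$ for the uncentered maximal function over balls of $\RR^n$.

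\subsection{Assumptions on the nonlinear structure}

Given $0<\Lambda_0\le\Lambda_1$, let $\mathfrak A$ be the class of maps $\A:\RR^{N\times n}\to\RR^{N\times n}$ with $\A(0)=0$ and
\begin{equation}\label{structure}
\begin{aligned}
(\A(\xi)-\A(\eta))\cdot(\xi-\eta)&\ge\Lambda_0(|\xi|+|\eta|)^{p-2}|\xi-\eta|^2,\\
|\A(\xi)-\A(\eta)|&\le\Lambda_1(|\xi|+|\eta|)^{p-2}|\xi-\eta|.
\end{aligned}
\end{equation}
This class is compact for locally uniform convergence, and it is invariant under the rescaling $\A_\tau(\xi)=\tau^{1-p}\A(\tau\xi)$. By coercivity and Brouwer's theorem, each $\A\in\mathfrak A$ is onto, and so is $a\mapsto\A(a\otimes e)e$ on $\RR^N$ for each unit vector $e$. In \eqref{main} we assume only that $\A(z,\xi)$ is measurable in $z$ and that $\A(z,\cdot)\in\mathfrak A$ for a.e.\ $z$.

A \emph{regular integrand of degree $p$} is a positively $p$-homogeneous function $W$ that is smooth and has positive definite Hessian away from the origin. Then $D^2W(\xi)$ is comparable to $|\xi|^{p-2}$, so $DW\in\mathfrak A$ for suitable $\Lambda_0,\Lambda_1$. The Legendre transform $W^*$ is a regular integrand of degree $p'$.

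\subsection{Very weak solutions}

\begin{definition}
Let $f,h\in L^{q_0}(\Omega_T)$. A function $u\in L^{q_0}(0,T;W_0^{1,q_0}(\Omega))$ is a \emph{very weak solution} of \eqref{main} if
\[
\iint_{\Omega_T}-u\cdot\varphi_t+\A(z,\nabla u+h)\cdot\nabla\varphi\,dz=\iint_{\Omega_T}|f|^{p-2}f\cdot\nabla\varphi\,dz
\qquad\text{for all }\varphi\in C_c^\infty(\Omega\times[0,T)).
\]
A \emph{local solution} of an elliptic or parabolic system is a distributional solution with $u\in L^1_{\rm loc}$ and $\nabla u\in L^{q_0}_{\rm loc}$. No initial or boundary condition is imposed on it.
\end{definition}

The requirement on a local solution says only that $\nabla u$ and the flux are locally integrable.

\subsection{Radial fields and cones}

An $\RR^{n\times n}$-valued field is of \emph{type 1} if it is a gradient, and of \emph{type 2} if it is divergence free. If $Y\in L^1(\RR^n)$ has compact support, $Z\in L^\infty(\RR^n)$, and the two fields are of different types, then
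\begin{equation}\label{orth}
\int_{\RR^n}Y\cdot Z\,dx=0 .
\end{equation}
For $\theta\ge0$ and $|e|=1$, set
\[
M^1_\theta(e)=I-\theta\,e\otimes e,\qquad M^2_\theta(e)=I-\frac{\theta}{n-1}(I-e\otimes e).
\]
Both matrices have trace $n-\theta$, and $M_\theta^2(e)\le I$. Hence
\begin{equation}\label{pairing}
M^1_\theta(e)\cdot M^2_{\theta'}(e')\ge n-\theta-\theta' .
\end{equation}
For $\ve>0$, define
\[
\omega_{\theta,\ve}(x)=\max\{|x|,\ve\}^{-\theta},\qquad
Z^i_{\theta,\ve}(x)=\begin{cases}\ve^{-\theta}I,&|x|<\ve,\\ |x|^{-\theta}M^i_\theta(x/|x|),&|x|>\ve.\end{cases}
\]
The field $Z^i_{\theta,\ve}$ is of type $i$. Indeed, $Z^1_{\theta,\ve}=\nabla(x\,\omega_{\theta,\ve})$. The field $Z^2_{\theta,\ve}$ is divergence free on both sides of $\partial B_\ve$, and its normal component is continuous.

Fix $i\in\{1,2\}$ and $0<\gamma<n$. Let
\[
\mathcal S=\{M^i_\theta(e):0\le\theta\le\gamma,\ |e|=1\},\qquad \K=\text{the convex cone generated by }\mathcal S,\qquad \varrho(\xi)=\dist(\xi,\K).
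\]
The cone $\K$ is closed, because the trace is positive on the compact set $\mathcal S$. The function $\varrho$ is convex, positively homogeneous and $1$-Lipschitz, and it is non-increasing in all directions belonging to $\K$. Projecting onto $\K$, we obtain
\begin{equation}\label{trace}
|\xi|\le C\tr\xi+C\varrho(\xi).
\end{equation}
In the same way, \eqref{pairing} shows that for $j\ne i$ and $0\le\beta<n-\gamma$,
\begin{equation}\label{dual}
Z^j_{\beta,\ve}(x)\cdot\xi\ \ge\ \omega_{\beta,\ve}(x)\big(c|\xi|-C\varrho(\xi)\big),
\end{equation}
with $c,C>0$ depending only on $n,\beta,\gamma$.

\section{Some well known lemmas}\label{s3}

Let $\sigma_k(\xi)$ denote the sum of the principal $k\times k$ minors of $\xi$.

\begin{lemma}\label{nullform}
Suppose that either $i=1$, $1\le k\le n$ and $P=\sigma_k$, or $i=2$, $k=2$ and $P(\xi)=(\tr\xi)^2-(n-1)|\xi|^2$. Then $\int P(Y)\,dx\le0$ for every bounded, compactly supported field $Y$ of type $i$. If $\gamma<n/k$, then $P>0$ on $\K\setminus\{0\}$.
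\end{lemma}

\begin{proof}
Let $i=1$. The integral vanishes since minors are null Lagrangians. By G\aa rding's theorem \cite{Garding,CNS}, the symmetric matrices with $\sigma_1,\dots,\sigma_k>0$ form a convex cone. This cone contains $\mathcal S$, because $\sigma_j(M^1_\theta)=\binom nj(1-j\theta/n)$.

Let $i=2$; here $P$ is Tartar's quadratic form \cite{Tartar}. If $\xi e=0$ for a unit vector $e$, then $|\tr\xi|^2=|\xi\cdot(I-e\otimes e)|^2\le(n-1)|\xi|^2$. Plancherel's theorem gives the inequality. The cone $\{\tr\xi>\sqrt{n-1}\,|\xi|\}$ is convex, and it contains $\mathcal S$ because $P(M^2_\theta)=n-2\theta$.
\end{proof}

\begin{lemma}\label{cutoff}
Let $1<s<\infty$, and let $Y\in L^s(B_{2r})$ be of type $i$. There is a field $\tilde Y=\zeta Y+Z$ of type $i$ in $\RR^n$, supported in $\overline{B_{2r}}$, such that $0\le\zeta\le1$, $\tilde Y=Y$ in $B_r$, and for every $\tau>0$,
\[
\|Z\|_{L^s}\le\tau\|Y\|_{L^s(B_{2r})}+C(n,s,\tau)\,r^{n/s}\fint_{B_{2r}}|Y|\,dx .
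\]
\end{lemma}

\begin{proof}
By scaling, let $r=1$. Take $\zeta\in C_c^\infty(B_2)$ with $0\le\zeta\le1$ and $\zeta=1$ in $B_1$. If $Y=\nabla v$, normalize $\int_{B_2}v=0$ and put $Z=v\otimes\nabla\zeta$. If $\dv Y=0$, use Bogovski\u\i's operator \cite[Section III.3]{Galdi} to solve $\dv Z=-Y\nabla\zeta$ in $W_0^{1,s}(B_2\setminus\overline{B_1})$. In both cases $Y\mapsto Z$ is linear and compact in $L^s$. A bounded sequence in $L^s$ that tends to zero in $L^1$ tends to zero weakly, so the estimate follows by contradiction.
\end{proof}

\begin{theorem}[\cite{BG,BDGO}]\label{scalar}
Let $p>2-\frac1{n+1}$, and let $\mu$ be a finite signed measure on $\Omega_T$. The scalar equation $v_t-\dv|\nabla v|^{p-2}\nabla v=\mu$ with zero initial datum has a distributional solution that belongs to $L^q(0,T;W_0^{1,q}(\Omega))$ for all $1\le q<p-\frac n{n+1}$.
\end{theorem}

\section{Main theorems}\label{s4}

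We begin with the weighted a priori estimate.

\begin{theorem}\label{weighted}
Let $i=1$ and $1\le s<n$, or let $i=2$ and $1<s<2$. Let $0<\gamma<n/(s+1)$. There is $C_*=C_*(n,s,\gamma)$ such that
\begin{equation}\label{west}
\int_{\RR^n}|Y|^s\,\omega_{\gamma,\ve}\,dx\le C_*\int_{\RR^n}\varrho(Y)^s\,\omega_{\gamma,\ve}\,dx
\end{equation}
for every $\ve>0$ and every compactly supported $Y\in L^s(\RR^n)$ of type $i$. For $i=1$ and $s\ge n$, the same holds if $\gamma$ is sufficiently small in terms of $n$ and $s$.
\end{theorem}

Our principal result concerns the datum $F=|x|^{-\alpha}I$. It belongs to $L^{p'}_{\rm loc}$, and so lies within the duality pairing, exactly when $\alpha<n/p'$.

\begin{theorem}[Non-existence]\label{nonexistence}
Let $N=n$, $\frac32<p<n+1$ and
\[
\frac n{p'}<\alpha<n\min\{1,p-1\},\qquad F(x)=|x|^{-\alpha}I .
\]
There is a regular integrand $W$ of degree $p$ with the following properties.
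\begin{enumerate}
\item[(i)] The system $-\dv DW(\nabla u)=-\dv F$ has no local solution in any ball $B_R$.
\item[(ii)] If $p\ge2$, the system $u_t-\dv DW(\nabla u)=-\dv F$ has no local solution in any cylinder $B_R\times(t_1,t_2)$.
\end{enumerate}
For $p\ge n+1$, both statements hold if $\alpha<n$ is sufficiently close to $n$. For $p\ge2$, they remain true for a mollification of $W$, which is smooth everywhere and has Hessian comparable to $(1+|\xi|)^{p-2}$.
\end{theorem}

\begin{corollary}\label{cor1}
Let $N=n$. In each of the following cases there are a regular integrand $W$ of degree $p$ and a datum for which the elliptic system has no local solution near the origin. If $p\ge2$, the parabolic system has none either.
\begin{enumerate}
\item[(i)] $\frac32<p<n+1$, and the right-hand side is $-\dv|f|^{p-2}f$ with $f\in L^q_{\rm loc}$, for any prescribed $q\in[q_0,p)$.
\item[(ii)] $\frac32<p<n$, and the right-hand side is a function $\mu\in L^m_{\rm loc}$, for any prescribed $m\in\big[1,\frac{np}{np-n+p}\big)$.
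\end{enumerate}
\end{corollary}

\begin{proof}
For (i), choose $n/p'<\alpha<n(p-1)/q$ and $f=|F|^{p'-2}F$. For (ii), choose $n/p'<\alpha<\min\{n/m-1,\,n(p-1)\}$. Then $\alpha<n-1$, and $-\dv F$ is the function $\alpha x|x|^{-\alpha-2}\in L^m_{\rm loc}$.
\end{proof}

Both ranges are optimal, since at $q=p$, respectively $m=\frac{np}{np-n+p}$, the elliptic system has a weak solution. Together with the results for $p\ge n$ recalled in the introduction, (ii) shows that for $p>2-1/n$, problem \eqref{measure} is solvable for all strongly monotone systems and all measures if and only if $p\ge n$.

We now state the positive result.

\begin{theorem}[Existence]\label{existence}
Assume one of the following:
\[
\text{\rm(a) } 1<p<2;\qquad \text{\rm(b) } p>2\text{ and }N=1;\qquad \text{\rm(c) } p>2\text{ and }\A(z,-\xi)=-\A(z,\xi).
\]
There are $\bar q>q_0$ and $C$, depending only on $n,N,p,\Lambda_0,\Lambda_1$, such that for all $q\in[q_0,\bar q]$ and $f,h\in L^q(\Omega_T)$, problem \eqref{main} has a very weak solution $u\in C(\overline{\Omega_T})\cap L^q(0,T;W_0^{1,q}(\Omega))$ with
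\[
\iint_{\Omega_T}|\nabla u|^q\,dz\le C\iint_{\Omega_T}|f|^q+|h|^q\,dz .
\]
In particular, \eqref{main} has a very weak solution for all $f,h\in L^{q_0}(\Omega_T)$.
\end{theorem}

\begin{corollary}\label{cor2}
Assume \textup{(a)}, \textup{(b)} or \textup{(c)}, and let $p>2-\frac1{n+1}$. For every finite $\RR^N$-valued measure $\mu$ on $\Omega_T$, the system $u_t-\dv\A(z,\nabla u)=\mu$ with zero initial datum has a distributional solution in $L^q(0,T;W_0^{1,q}(\Omega))$ for some $q>q_0$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{scalar} to each component of $\mu$. This gives $v$ with $v_t-\dv|f|^{p-2}f=\mu$, where $\nabla v,f\in L^q$ for some $q\in(q_0,\bar q]$. Solve \eqref{main} with this $f$ and with $h=\nabla v$, and add $v$ to the solution.
\end{proof}

\begin{remark}
By Theorems \ref{nonexistence} and \ref{existence}, problem \eqref{main} is solvable for all systems and all data if and only if $p<2$. For $p>2$, the symmetry assumption in (c) cannot be dropped.

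The solutions in Theorem \ref{existence} are not unique (Remark \ref{nonunique}). For data in $L^q$ with $q>\bar q$, we obtain only $\nabla u\in L^{\bar q}$. We do not decide existence for odd elliptic systems, or for odd parabolic systems with $p=2$.
\end{remark}

\section{A priori estimates}\label{s5}

In this section we prove Theorem \ref{weighted}. By mollification, we may assume that $Y\in C_c^\infty(\RR^n)$. We first obtain a weighted estimate in $L^1$, then an unweighted estimate in $L^s$, and finally we combine the two.

\begin{lemma}\label{L1}
If $0\le\beta<n-\gamma$ and $r>0$, then
\[
\int|Y|\,\omega_{\beta,r}\,dx\le C(n,\beta,\gamma)\int\varrho(Y)\,\omega_{\beta,r}\,dx .
\]
\end{lemma}

\begin{proof}
Integrate \eqref{dual} with $\xi=Y(x)$ and use \eqref{orth}.
\end{proof}

If $s=1$, then $\gamma<n/2$, and the choice $\beta=\gamma$ proves Theorem \ref{weighted}. This is all that is needed for $p=2$. From now on, let $s>1$.

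\begin{lemma}\label{Ls}
Under the assumptions of Theorem \ref{weighted}, every compactly supported $Y\in L^s(\RR^n)$ of type $i$ satisfies $\|Y\|_{L^s}\le C\|\varrho(Y)\|_{L^s}$.
\end{lemma}

\begin{proof}
Again we may take $Y$ smooth. Suppose first that $i=1$ and $s\ge n$. Write $Y^\circ=Y-\frac1n(\tr Y)I$. Since $Y$ is a gradient, $\dv\dv Y^\circ=\frac{n-1}n\Delta\tr Y$, so the Calder\'on--Zygmund inequality gives $\|Y\|_{L^s}\le C(n,s)\|Y^\circ\|_{L^s}$. For $\gamma\le1$ we also have $|Y^\circ|\le\varrho(Y)+C(n)\gamma|Y|$. The claim follows for small $\gamma$.

In the other cases put $k=\lfloor s\rfloor+1$. Then $s<k$ and $\gamma<n/k$, and Lemma \ref{nullform} applies. By homogeneity and compactness, $|\xi|^k\le C'P(\xi)+C\varrho(\xi)^k$ for some $C',C>0$. Hence
\begin{equation}\label{Lk}
\int|X|^k\,dx\le C\int\varrho(X)^k\,dx
\end{equation}
for every bounded, compactly supported $X$ of type $i$.

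We apply \eqref{Lk} to a truncation of $Y$ obtained by averaging at a variable scale. Let $\lambda>0$ and $0<\eta<1$. The set $E_\lambda=\{\mm|Y|\le\lambda\}$ is closed and has bounded complement. For $y\in B_1$, define
\[
T_y(x)=x+\eta\dist(x,E_\lambda)\,y,\qquad
J_y=\begin{cases}\nabla T_y,&i=1,\\ \cof\nabla T_y,&i=2,\end{cases}\qquad
Y_\lambda(x)=\fint_{B_1}Y(T_y(x))J_y(x)\,dy .
\]
The field $Y_\lambda$ is bounded and compactly supported. It is of type $i$, by the chain rule if $i=1$ and by Piola's identity if $i=2$. Moreover $|J_y-I|\le C\eta$. Set
\[
a(x)=\fint_{B_1}|Y(T_y(x))|\,dy,\qquad b(x)=\fint_{B_1}\varrho\big(Y(T_y(x))\big)\,dy .
\]
On $E_\lambda$ we have $a=|Y|\le\lambda$. For $x\notin E_\lambda$, the ball about $x$ of radius $2\dist(x,E_\lambda)$ meets $E_\lambda$. Therefore
\[
a\le C\eta^{-n}\lambda,\qquad b\le\min\{a,\mm\varrho(Y)\}\qquad\text{in }\RR^n .
\]
Jensen's inequality and \eqref{trace} give, with $C$ independent of $\eta$,
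\[
\varrho(Y_\lambda)\le b+C\eta a,\qquad a\le C|Y_\lambda|+C\eta a+Cb .
\]
Thus \eqref{Lk} yields $\int a^k\le C\int(b^k+\eta^ka^k)$. We fix $\eta$ small enough to absorb the last term, and obtain
\[
\int_{E_\lambda}|Y|^k\,dx\le C\int\min\{\lambda,\mm\varrho(Y)\}^k\,dx .
\]
Multiply by $\lambda^{s-k-1}$ and integrate over $(0,\infty)$. By Fubini's theorem and the maximal theorem,
\[
\int|Y|^k(\mm|Y|)^{s-k}\,dx\le C\int(\mm\varrho(Y))^s\,dx\le C\int\varrho(Y)^s\,dx .
\]
Finally, H\"older's inequality gives
\[
\int|Y|^s\,dx\le\Big(\int|Y|^k(\mm|Y|)^{s-k}\,dx\Big)^{s/k}\Big(\int(\mm|Y|)^s\,dx\Big)^{1-s/k},
\]
and a second use of the maximal theorem proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{weighted}}

Since $\gamma(s+1)<n$, we can choose $\beta>0$ with
\begin{equation}\label{beta}
\gamma<n-\beta<\kappa:=\frac{n-\gamma}s .
\end{equation}
Put $\nu=\kappa-(n-\beta)>0$. For $j\ge0$, let $r_j=2^j\ve$ and
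\[
a_j=r_j^{-\gamma/s}\|Y\|_{L^s(B_{r_j})},\qquad b_j=r_j^{-\gamma/s}\|\varrho(Y)\|_{L^s(B_{r_j})}.
\]
For $\theta>0$, the weight $\omega_{\theta,r_j}$ is comparable to $\sum_{l\ge j}r_l^{-\theta}\chi_{B_{r_l}}$. In particular, the two integrals in \eqref{west} are comparable to $\sum a_j^s$ and $\sum b_j^s$, and both sums are finite. Lemma \ref{L1} and H\"older's inequality give
\[
r_j^{\kappa}\fint_{B_{r_j}}|Y|\,dx\le Cr_j^{\kappa+\beta-n}\sum_{l\ge j}r_l^{-\beta}\int_{B_{r_l}}\varrho(Y)\,dx\le C\sum_{l\ge j}2^{-\nu(l-j)}b_l .
\]
Now apply Lemma \ref{Ls} to the field $\tilde Y$ of Lemma \ref{cutoff} with $r=r_j$. As $\varrho(\tilde Y)\le\zeta\varrho(Y)+|Z|$, we get
\[
a_j\le Cb_{j+1}+C\tau a_{j+1}+C_\tau r_{j+1}^\kappa\fint_{B_{r_{j+1}}}|Y|\,dx\le C\tau a_{j+1}+C_\tau\sum_{l\ge j}2^{-\nu(l-j)}b_l .
\]
Take the $\ell^s$ norm in $j$ and choose $\tau$ with $C\tau\le1/2$. Young's inequality for convolutions gives $\sum a_j^s\le C\sum b_j^s$, which is \eqref{west}. \qed

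\section{Proof of Theorem \ref{nonexistence}}\label{s6}

\subsection{Construction of the integrand}

\begin{lemma}\label{integrand}
Let $i\in\{1,2\}$, $0<\gamma<n$ and $s\ge1$. There is $C_1=C_1(n,\gamma)$ with the following property. For every $L>0$ there is a regular integrand $V$ of degree $s+1$ such that
\begin{equation}\label{key}
M\cdot DV(\xi)\le C_1|\xi|^s-L\varrho(\xi)^s\qquad\text{for all }M\in\mathcal S,\ \xi\in\RR^{n\times n}.
\end{equation}
\end{lemma}

\begin{proof}
For $\delta,K>0$, let
\[
g(\xi)=\varrho(\xi)-\delta\tr\xi,\qquad V_0(\xi)=\frac1{s+1}\big(|\xi|^{s+1}+Kg_+(\xi)^{s+1}\big).
\]
The function $V_0$ is convex and homogeneous of degree $s+1$. Where $g>0$ we have $\xi\notin\K$, so $\varrho$ is $C^1$ there. It follows that $V_0\in C^1$, and that $M\cdot Dg\le-\delta(n-\gamma)$ on $\{g>0\}$ for $M\in\mathcal S$. Consequently
\[
M\cdot DV_0(\xi)\le|M||\xi|^s-K\delta(n-\gamma)g_+(\xi)^s .
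\]
On the other hand, $\varrho^s\le2^sg_+^s+(2\delta\sqrt n\,|\xi|)^s$. Choose $\delta$ with $L(2\delta\sqrt n)^s\le1$, and then $K$ with $K\delta(n-\gamma)=2^sL$. Then $V_0$ satisfies \eqref{key} with the constant $\max_{\mathcal S}|M|+1$.

Finally, set $V(\xi)=\int V_0(T\xi)\psi(T)\,dT$, where $\psi$ is a smooth probability density on the linear maps of $\RR^{n\times n}$, concentrated near the identity. This function is homogeneous of degree $s+1$ and smooth away from the origin. Its Hessian is positive definite because of the term $|\xi|^{s+1}$. As $\psi$ concentrates, $DV\to DV_0$ uniformly on the unit sphere. So \eqref{key} holds with $C_1=\max_{\mathcal S}|M|+2$.
\end{proof}

\subsection{The case $p\ge2$}

A solution of the elliptic system is a time independent solution of the parabolic one, so it suffices to prove (ii). Take
\[
i=1,\qquad s=p-1,\qquad\gamma=n-\alpha\in(0,n/p).
\]
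Theorem \ref{weighted} applies; if $p\ge n+1$, this is where $\alpha$ has to be close to $n$. Let $V$ be given by Lemma \ref{integrand} with $L=(C_1+2)C_*$, and let $W$ be either $V$ or a mollification of $V$. Mollification changes $DV$ by at most $C(1+|\xi|^{s-1})$. In both cases, therefore,
\begin{equation}\label{key2}
M\cdot DW(\xi)\le(C_1+1)|\xi|^s-L\varrho(\xi)^s+C\qquad(M\in\mathcal S).
\end{equation}

Suppose that $u$ is a local solution in $Q=B_R\times(t_1,t_2)$. After shrinking $Q$, we have $u\in L^1(Q)$ and $\nabla u\in L^s(Q)$. Fix a radial $\zeta\in C_c^\infty(B_R)$ with $\zeta=1$ in $B_{R/2}$. Fix also $\chi=\chi_0^n$, where $0\le\chi_0\in C_c^\infty(t_1,t_2)$ does not vanish identically. For $0<\ve<R/2$, put
\[
\omega=\omega_{\gamma,\ve},\qquad \phi(x)=\zeta(x)\,x\,\omega(x),\qquad v(x,t)=\zeta(x)\Big(u(x,t)-\fint_{B_R}u(y,t)\,dy\Big).
\]
By Poincar\'e's inequality, $\nabla v\in L^s(Q)$. In what follows, constants may depend on $u$, $\zeta$ and $\chi$, but not on $\ve$. Note that $\int_{B_R}\omega\,dx\le C$, and that $\omega$ and $\nabla\phi$ are bounded by $C$ outside $B_{R/2}$.

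The fluxes are integrable, so the Lipschitz function $\chi\phi$ is an admissible test function. This gives
\[
\iint_Q\chi\,F\cdot\nabla\phi\,dz=\iint_Q\chi\,DW(\nabla u)\cdot\nabla\phi\,dz-\iint_Q\chi'\,u\cdot\phi\,dz=:I+II .
\]
We have $F\cdot\nabla\phi=(n-\gamma)|x|^{-n}$ for $\ve<|x|<R/2$, and $F\cdot\nabla\phi>0$ in $B_\ve$. Hence the left-hand side is at least $c\log(1/\ve)-C$.

\begin{description}
\item[Estimate for $I$:] In $B_{R/2}$ we have $\nabla u=\nabla v$ and $\nabla\phi=\omega M$ with $M\in\mathcal S$. We use \eqref{key2}, and then Theorem \ref{weighted} on each time slice:
\[
I\le\iint_Q\chi\omega\big((C_1+1)|\nabla v|^s-L\varrho(\nabla v)^s\big)\,dz+C\le-\iint_Q\chi\omega|\nabla v|^s\,dz+C .
\]
\item[Estimate for $II$:] Write $x\omega=-\nabla\Phi$, where $\Phi(x)=\int_{|x|}^R\tau\max\{\tau,\ve\}^{-\gamma}d\tau$. As $\omega$ is radially non-increasing,
\[
0\le\Phi\le\omega^{1-1/n}\int_0^R\tau^{1-\gamma/n}\,d\tau\le C\omega^{1-1/n}.
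\]
Since $\int\phi\,dx=0$, we have $\int u\cdot\phi\,dx=\int v\cdot x\omega\,dx=\int\Phi\dv v\,dx$. Now use $|\chi'|\le C\chi^{1-1/n}$, Young's inequality and $|\nabla v|\le1+|\nabla v|^s$:
\[
|II|\le C\iint_Q(\chi\omega)^{1-1/n}|\nabla v|\,dz\le\iint_Q(\chi\omega+C)|\nabla v|\,dz\le\iint_Q\chi\omega|\nabla v|^s\,dz+C .
\]
\end{description}
The two estimates add up to $c\log(1/\ve)\le C$. This is false for small $\ve$, and (ii) is proved.

\subsection{The case $3/2<p<2$}

Here we apply the construction to the Legendre transform. Take
\[
i=2,\qquad s=\frac1{p-1}\in(1,2),\qquad\text{so that}\quad s+1=p',\quad \frac n{p'}<\alpha<\frac ns .
\]
As $\gamma\uparrow n/p'$, the number $\kappa=(n-\gamma)/s$ decreases to $n/p'$. So we can fix $\gamma\in(0,n/p')$ with $\kappa<\alpha$, and then fix $\beta$ as in \eqref{beta}. Let $V$ be given by Lemma \ref{integrand}, with $L$ to be chosen, and set $W(\xi)=V^*(-\xi)$.

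Suppose that $u$ is a local solution in $B_R$. After decreasing $R$, we have $u\in W^{1,1}(B_R)$. The field $S=-DW(\nabla u)$ satisfies
\[
S\in L^s(B_R),\qquad DV(S)=-\nabla u,\qquad\dv(S+F)=0 .
\]
Also $F\in L^s(B_R)$. By Lemma \ref{cutoff}, there is a compactly supported $Y\in L^s(\RR^n)$ of type 2 that equals $S+F$ in $B_{R/2}$.

Let $\ve<R/2$, and write $\|\cdot\|$ for the norm of $L^s(B_{R/2},\omega_{\gamma,\ve}\,dx)$. We denote by $c_2,C_2$ positive constants depending only on $n,p,\alpha,\beta,\gamma$. The constant $C$ may also depend on $u$, $R$ and $L$, but not on $\ve$. Since $\kappa<\alpha<n/s$, we have $\|F\|\le C_2\ve^{\kappa-\alpha}$. Theorem \ref{weighted} for $Y$ therefore gives
\begin{equation}\label{e1}
\|S\|\le C_2\|\varrho(S)\|+C_2\ve^{\kappa-\alpha}+C .
\end{equation}
With $\zeta$ as before, apply \eqref{orth} to $\nabla(\zeta u)$ and $Z^2_{\gamma,\ve}$. We get $\int_{B_{R/2}}Z^2_{\gamma,\ve}\cdot DV(S)\,dx\ge-C$, and then \eqref{key} yields
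\[
L\|\varrho(S)\|^s\le C_1\|S\|^s+C .
\]
If $L$ is large in terms of $C_1$ and $C_2$, this and \eqref{e1} imply
\begin{equation}\label{e2}
\|\varrho(S)\|\le C_2L^{-1/s}\ve^{\kappa-\alpha}+C .
\end{equation}

Next apply \eqref{orth} to $Y$ and $Z^1_{\beta,\ve}$. As $F\cdot Z^1_{\beta,\ve}>0$, inequality \eqref{dual} gives
\[
c_2\ve^{n-\alpha-\beta}\le\int_{B_{R/2}}F\cdot Z^1_{\beta,\ve}\,dx\le-\int_{B_{R/2}}S\cdot Z^1_{\beta,\ve}\,dx+C\le C_2\int_{B_{R/2}}\varrho(S)\,\omega_{\beta,\ve}\,dx+C .
\]
By \eqref{beta}, we have $(\beta-\gamma/s)s'>n$. H\"older's inequality thus bounds the last integral by $C_2\ve^{n-\beta-\kappa}\|\varrho(S)\|$. Inserting \eqref{e2}, we arrive at
\[
c_2\le C_2L^{-1/s}+C\ve^{\alpha-\kappa}+C\ve^{\alpha+\beta-n}.
\]
Both powers of $\ve$ are positive. We choose $L$ so large that $C_2L^{-1/s}<c_2$; this choice does not depend on $u$ or $R$. Letting $\ve\to0$ gives a contradiction. \qed

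\section{Proof of Theorem \ref{existence}}\label{s7}

We treat the gradient and the flux as independent unknowns. For a state $U=(E,B)\in\RR^{N\times n}\times\RR^{N\times n}$, a map $\A\in\mathfrak A$ and $q_0\le q\le p$, put
\[
[U]=\max\{|E|,|B|^{1/(p-1)}\},\qquad \Err_q(U)=|\A(E)-B|\,[U]^{q-p+1}.
\]
The function $\Err_q(U)$ is jointly continuous in $(q,\A,U)$ and is at most $C[U]^q$. It vanishes exactly when $B=\A(E)$.

\subsection{Oscillating test fields}

A \emph{test field} in an open set $O\subset\RR^{n+1}$ is a pair $V=(\nabla\varphi,Y)$ with $\varphi,Y\in C_c^\infty(O)$ and $\varphi_t=\dv Y$.

Let $V$ be a test field in a box $Q$, that is, in a product of intervals. Then $(r\varphi,Y)(x/r,t/r^2)$ defines a test field with the same distribution of values in a smaller box. Given a bounded open set $O$, tile $\RR^{n+1}$ by translates of the smaller box, and put a copy of this field in each tile contained in $O$. Call the result $V^r$. Its potential $\varphi^r$ is $O(r)$ uniformly. By the Riemann--Lebesgue lemma,
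\begin{equation}\label{RL}
\lim_{r\to0}\iint_Og(z,V^r(z))\,dz=\iint_O\Big(\fint_Qg(z,V(z'))\,dz'\Big)dz
\end{equation}
for every Carath\'eodory function $g$ with $\sup_{|U|\le K}|g(\cdot,U)|\in L^1(O)$ for all $K$.

For a continuous function $g\ge0$ of the state, define
\[
\bar g(U)=\inf\Big\{\fint_Qg(U+V)\,dz:\ V\text{ a test field in }Q\Big\}\le g(U).
\]
By \eqref{RL}, the infimum is the same for all boxes $Q$. Let
\[
\Lambda=\{(0,B)\}\cup\{(a\otimes e,B):\ |e|=1,\ Be=0\}.
\]

\begin{lemma}\label{convex}
The function $\bar g$ is convex along every line with direction in $\Lambda$. In particular, it is convex in $B$ and rank-one convex in $E$.
\end{lemma}

\begin{proof}
Let $U=\theta U_1+(1-\theta)U_2$ with $U_1-U_2=(\hat E,\hat B)\in\Lambda$, and let $\ve>0$. Choose a smooth $1$-periodic function $\chi$ with mean zero and values in $[-\theta,1-\theta]$. We require it to equal $1-\theta$ on a fraction at least $\theta-\ve$ of the period, and $-\theta$ on a fraction at least $1-\theta-\ve$. Let $\chi_1,\chi_2$ be periodic with $\chi_2''=\chi_1'=\chi$. Let $\zeta\in C_c^\infty(Q)$ satisfy $0\le\zeta\le1$, with $\zeta=1$ on most of $Q$.

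We define a test field row by row:
\[
\varphi^l=\dv\Psi^l,\qquad Y^l=\partial_t\Psi^l+\dv\Sigma^l,\qquad \Sigma^l\text{ antisymmetric}.
\]
If $\hat E=0$, take $\Psi^l=j^{-1}\zeta\chi_1(jt)\hat B^l$ and $\Sigma^l=0$. If $\hat E=a\otimes e$ and $\hat Be=0$, take
\[
\Psi^l=j^{-2}\zeta\,\chi_2(je\cdot x)\,a^le,\qquad \Sigma^l=j^{-1}\zeta\,\chi_1(je\cdot x)\,(\hat B^l\otimes e-e\otimes\hat B^l).
\]
Then $V=\zeta\chi\,(\hat E,\hat B)+O(1/j)$, where $\chi$ is evaluated at $jt$ or at $je\cdot x$. For large $j$, the field $U+V$ is bounded independently of $\ve$. It is within $\ve$ of $U_1$ and of $U_2$ on two disjoint open sets, which occupy fractions at least $\theta-2\ve$ and $1-\theta-2\ve$ of $Q$.

Given any test fields $V_1,V_2$, add $V_1^r$ on the first set and $V_2^r$ on the second. Letting $r\to0$ and then $\ve\to0$, we obtain
\[
\bar g(U)\le\theta\fint g(U_1+V_1)+(1-\theta)\fint g(U_2+V_2).
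\]
Taking the infimum over $V_1$ and $V_2$ proves the lemma.
\end{proof}

\subsection{A Liouville theorem}

\begin{lemma}\label{liouville}
Let $\A\in\mathfrak A$, and assume \textup{(a)}, \textup{(b)} or \textup{(c)}. Then $G:=\overline{\Err_{q_0}}$ vanishes identically.
\end{lemma}

\begin{proof}
We have $0\le G\le C[U]^{q_0}$ and $G(E,\A(E))=0$. By Lemma \ref{convex}, $G$ is convex in each coordinate separately. The growth bound then implies
\begin{equation}\label{lip}
|G(U)-G(U')|\le CR^{q_0}\big(R^{-1}|E-E'|+R^{1-p}|B-B'|\big)\qquad\text{if }[U],[U']\le R .
\end{equation}

\emph{Case $p<2$.} Here $q_0=1$. For $E_1$ of rank one, the limit
\[
\vartheta(E_1)=\lim_{\tau\to\infty}\tau^{-1}G(E+\tau E_1,B)
\]
exists by convexity. It does not depend on $(E,B)$, by \eqref{lip} with $R$ comparable to $\tau$. Convexity also gives $G(E+\tau E_1,B)\le G(E,B)+\tau\vartheta(E_1)$ for $\tau\ge0$.

The state $(\tau E_1,0)$ is a convex combination of $(\tau E_1,\A(\tau E_1))$ and $(\tau E_1,-\ve\A(\tau E_1))$, with weights $\frac\ve{1+\ve}$ and $\frac1{1+\ve}$. Hence
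\[
(1+\ve)G(\tau E_1,0)\le\tau\vartheta(E_1)+G(0,-\ve\A(\tau E_1))\le\tau\vartheta(E_1)+C\ve^{\frac1{p-1}}\tau|E_1| .
\]
Dividing by $\tau\to\infty$, we find $\ve\vartheta(E_1)\le C\ve^{1/(p-1)}|E_1|$. As $1/(p-1)>1$, it follows that $\vartheta(E_1)=0$. So $G$ is non-increasing in every rank-one direction of $E$, and therefore does not depend on $E$. Since $\A$ is onto, $G=0$.

\emph{Case $p>2$.} Here $q_0=p-1$. The limit
\[
\vartheta(B_1)=\lim_{\tau\to\infty}\tau^{-1}G(E,B+\tau B_1)
\]
does not depend on $(E,B)$, by \eqref{lip} with $R$ comparable to $\tau^{1/(p-1)}$. The function $\vartheta\ge0$ is convex and positively homogeneous, and $G(E,B)\le\vartheta(B-\A(E))$. It suffices to prove that $\vartheta=0$.

Along a sequence $\tau\to\infty$, the maps $\A_\tau$ converge to some $\A_\infty\in\mathfrak A$, and the functions $\tau^{1-p}G(\tau E,\tau^{p-1}B)$ converge locally uniformly to some $G_\infty\ge0$. This limit is convex along $\Lambda$ and satisfies \eqref{lip}. Moreover,
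\begin{equation}\label{blow}
G_\infty(0,B)=\vartheta(B),\qquad G_\infty(E,B)\le\vartheta(B-\A_\infty(E)).
\end{equation}
Let $E_1$ have rank one, and put $B_1=\A_\infty(E_1)$. Splitting $(0,B_1)$ between $(E_1,B_1)$ and $(-\ve E_1,B_1)$ gives
\[
(1+\ve)\vartheta(B_1)\le\vartheta\big(B_1-\A_\infty(-\ve E_1)\big)\le\vartheta(B_1)+C\ve^{p-1}|E_1|^{p-1}.
\]
As $p-1>1$, we conclude that $\vartheta(B_1)=0$. Thus the closed convex cone $\mathcal R=\{\vartheta=0\}$ contains $\A_\infty(a\otimes e)$ for all $a$ and $e$. If $N=1$, these values fill $\RR^{N\times n}$, and we are done.

Suppose now that $\A$ is odd. Then $\A_\infty$ is odd, $G$ and $\vartheta$ are even, and $\mathcal R$ is a linear subspace. Assume that some $M$ with $|M|=1$ is orthogonal to $\mathcal R$. Fix unit vectors $a,e$, put $E_1=a\otimes e$, and for small $\ve>0$ let
\[
B_\pm=\A_\infty(\ve M\pm E_1),\qquad B_\ve=\tfrac12(B_++B_-)=\tfrac12\big(\A_\infty(E_1+\ve M)-\A_\infty(E_1-\ve M)\big).
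\]
By \eqref{structure}, $B_\ve\cdot M\ge c\ve$ and $|B_\ve|\le C\ve$. The map $a'\mapsto\A_\infty(a'\otimes e)e$ is onto, so there is $H\in\mathcal R$ with $He=\frac12(B_+-B_-)e$. The two states
\[
U_\pm=(\ve M\pm E_1,\ B_\pm\mp H)
\]
differ by an element of $\Lambda$, and $G_\infty(U_\pm)=0$ by \eqref{blow}. Hence $G_\infty(\ve M,B_\ve)=0$. Now \eqref{lip} with $R=C\ve^{1/(p-1)}$ gives
\[
\vartheta(B_\ve)=G_\infty(0,B_\ve)\le C\ve^{1+\frac{p-2}{p-1}} .
\]
A limit point of $B_\ve/\ve$ therefore belongs to $\mathcal R$ and has positive scalar product with $M$. This contradiction shows that $\vartheta=0$.
\end{proof}

\subsection{Reduction of the error}

Compactness of $\mathfrak A$ turns Lemma \ref{liouville} into a uniform statement.

\begin{lemma}\label{point}
There are $\bar q\in(q_0,p)$ and $\ve_0>0$, depending only on $n,N,p,\Lambda_0,\Lambda_1$, with the following property. If $\A\in\mathfrak A$ satisfies \textup{(a)}, \textup{(b)} or \textup{(c)} and $q\in[q_0,\bar q]$, then for every state $U$,
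\[
\inf_V\fint_Q\Err_q(U+V)+\ve_0[V]^q\,dz\le\tfrac14\Err_q(U),
\]
where the infimum is over all test fields in $Q$.
\end{lemma}

\begin{proof}
If $V=(\nabla\varphi,Y)$ is a test field, so is $(\tau\nabla\varphi,\tau^{p-1}Y)(x,\tau^{p-2}t)$, in another box. Replacing $\A$ by a rescaling, we may therefore assume that $[U]=1$.

Let $F=\A(E)-B$, so that $\Err_q(U)=|F|\le1+\Lambda_1$. We may suppose that $F\ne0$. With $\theta=|F|/(1+\Lambda_1)$, write
\[
U=(1-\theta)U_1+\theta U_2,\qquad U_1=(E,\A(E)),\qquad U_2=\Big(E,\,B-\frac{1-\theta}\theta F\Big).
\]
Then $[U_2]\le C_3=C_3(p,\Lambda_1)$.

The pairs $(\A,U_2)$ with $\A$ as in the lemma and $[U_2]\le C_3$ form a compact set. For each of them, Lemma \ref{liouville} provides a test field $V$ with $\fint\Err_{q_0}(U_2+V)<1/8$. This inequality persists in a neighbourhood of $(q_0,\A,U_2)$. By a finite covering, there are $\bar q>q_0$ and $K$ such that for every such pair and every $q\in[q_0,\bar q]$, some test field with $|V|\le K$ satisfies $\fint\Err_q(U_2+V)<1/8$.

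Apply Lemma \ref{convex} to $g(U')=\Err_q(U')+\ve_0[U'-U]^q$. Since $\theta\le|F|$ and $q\ge p-1$,
\[
\bar g(U)\le g(U_1)+\theta\bar g(U_2)\le\ve_0|F|^{\frac q{p-1}}+|F|\big(\tfrac18+C\ve_0\big)\le\big(\tfrac18+C\ve_0\big)|F| .
\]
It remains to choose $\ve_0$ small.
\end{proof}

We now write $\Err_q(z,U)$ for the error associated with $\A(z,\cdot)$.

\begin{lemma}\label{step}
Let $q\in[q_0,\bar q]$, and let $U$ be a measurable field of states with $[U]\in L^q(\Omega_T)$. For every $\delta>0$ there is a test field $V=(\nabla\varphi,Y)$ in $\Omega_T$ with $|\varphi|\le\delta$ and
\[
\iint_{\Omega_T}\Err_q(z,U+V)+\ve_0[V]^q\,dz\le\frac12\iint_{\Omega_T}\Err_q(z,U)\,dz .
\]
\end{lemma}

\begin{proof}
Let $e_0=\iint\Err_q(z,U)\,dz$. If $e_0=0$, take $V=0$. Otherwise, let $V_0=0,V_1,V_2,\dots$ be dense, in the supremum norm, among the test fields in the unit box $Q$. The functions
\[
g_l(z)=\fint_Q\Err_q\big(z,U(z)+V_l(z')\big)+\ve_0[V_l(z')]^q\,dz'
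\]
are integrable, and $\inf_lg_l\le\frac14\Err_q(\cdot,U)$ a.e.\ by Lemma \ref{point}. By dominated convergence, $\iint\min_{l\le m}g_l\,dz<e_0/3$ for some $m$.

Partition $\Omega_T$ according to the first index at which this minimum is attained. Approximate the sets with indices $1,\dots,m$ in measure by disjoint open sets $O_l\subset\Omega_T$, and let $O_0$ be the rest of $\Omega_T$. If the approximation is close enough, then $\sum_{l=0}^m\iint_{O_l}g_l\,dz<e_0/2$. Put $V=V_l^r$ in $O_l$ for $l\ge1$, and $V=0$ in $O_0$. By \eqref{RL}, this field has the required properties for small $r$.
\end{proof}

\subsection{The iteration}

Start from $U_0=(h,|f|^{p-2}f)$, and define $U_{j+1}=U_j+V_j$. Here $V_j=(\nabla\varphi_j,Y_j)$ is given by Lemma \ref{step} for $U_j$, with $\delta=2^{-j}$. By induction,
\[
\iint_{\Omega_T}\Err_q(z,U_j)+[V_j]^q\,dz\le C\,2^{-j}\iint_{\Omega_T}|f|^q+|h|^q\,dz .
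\]
Hence $u=\sum\varphi_j$ converges uniformly and in $L^q(0,T;W_0^{1,q}(\Omega))$, with the bound stated in the theorem. Likewise, $Y=\sum Y_j$ converges in $L^{q/(p-1)}(\Omega_T)$. The identity
\[
\iint_{\Omega_T}-u\cdot\psi_t+Y\cdot\nabla\psi\,dz=0,\qquad\psi\in C_c^\infty(\Omega\times[0,T)),
\]
holds for every partial sum, and so it holds in the limit. Finally, $U_j\to(\nabla u+h,\,Y+|f|^{p-2}f)$ a.e., and the error of this limit vanishes by Fatou's lemma. This means that
\[
Y=\A(z,\nabla u+h)-|f|^{p-2}f\qquad\text{a.e.\ in }\Omega_T .
\]
Thus $u$ is a very weak solution of \eqref{main}. \qed

\begin{remark}\label{nonunique}
Let $(\nabla\varphi,Y)$ be any test field in $\Omega_T$. Starting the iteration from $U_0+(\nabla\varphi,Y)$, with smaller values of $\delta$, produces solutions that are arbitrarily close to $\varphi$ in the supremum norm. So \eqref{main} has infinitely many very weak solutions in $L^q(0,T;W_0^{1,q}(\Omega))$ for all data as in Theorem \ref{existence}.
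\end{remark}

\end{document}
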